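\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\tv}{\tilde v}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
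\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\newtheorem{propABC}[thmABC]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The birational section conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an infinite finitely generated field of characteristic $p>0$, for instance $\bF_p(z)$. We prove the birational form of Grothendieck's section conjecture over $K$, in all dimensions: for any field extension $F/K$, every section of $G_F\to G_K$ comes from a unique valuation whose residue field is purely inseparable over $K$. The proof combines the Langlands correspondence for function fields with a count of points over finite fields.
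\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\scriptsize \tableofcontents}

\section{Introduction}
\label{sec:intro}

Grothendieck's section conjecture \cite{Gro} predicts that the rational points of a hyperbolic curve $X$ over a finitely generated field $K$ can be read off from the \'etale fundamental group. Its birational version predicts that every section of the map $G_{K(X)}\to G_K$ of absolute Galois groups lands in the decomposition group of a rational point. The conjecture was stated in characteristic $0$. In characteristic $p$ one has to admit purely inseparable points as well, because Galois groups do not distinguish them from rational ones.

Koenigsmann \cite{Koe} proved the birational statement over $p$-adic fields, and Stix \cite{Sti13} treated higher dimensions. Over number fields, Hoshi \cite{Hos}, Stix \cite{Sti15} and Steklov \cite{Ste} gave criteria for a birational section to come from a point. Sa\"idi and Tyler \cite{SaT} reduced the case of finitely generated fields of characteristic $0$ to that of number fields. Bresciani \cite{Bre} proved the conjecture for sections satisfying a stronger lifting hypothesis; see also \cite{Pop}. All of this work is in characteristic $0$, and we know of no field of characteristic $p$ over which the conjecture had been established.

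In this paper we prove it over all infinite finitely generated fields of characteristic $p$.

\smallskip

Throughout, $p$ is a fixed prime and $\ell$ denotes a prime different from $p$. For a field $K$ we write $\Kb$ for an algebraic closure, $K^\perf\subseteq\Kb$ for the perfect closure, and $G_K=\Aut(\Kb/K)$. Sections are continuous homomorphisms, and ``almost all'' means all but finitely many.

\begin{thmABC}\label{thm:main}
Let $K$ be an infinite finitely generated field of characteristic $p$, let $F/K$ be any field extension, and let $s\colon G_K\to G_F$ be a section of the restriction map. Then there is a unique place $\xi\colon \overline F\to\Kb\cup\{\infty\}$ which is the identity on $\Kb$ and satisfies
\[
 \xi\circ s(g)=g\circ\xi\qquad\text{for all } g\in G_K.
\]
In particular, $s(G_K)$ lies in a decomposition group of a valuation of $F$ which is trivial on $K$ and whose residue field is purely inseparable over $K$.
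\end{thmABC}

\begin{corABC}\label{cor:main}
Let $X$ be a proper, geometrically integral variety over such a field $K$.
\begin{enumerate}
\item If $G_{K(X)}\to G_K$ has a section, then $X(K^\perf)\neq\emptyset$.
\item If $X$ is a normal curve, then every section lands in a decomposition group of a unique closed point of $X$. The points that occur are exactly those with purely inseparable residue field over $K$.
\end{enumerate}
\end{corABC}

The corollary follows by taking the centre of $\xi$ on $X$. For the uniqueness in (2), note that a place of $\overline{K(X)}$ above a closed point is equivariant as soon as $s(G_K)$ preserves its valuation ring. That every purely inseparable point occurs is Lemma~\ref{lem:split}.

\begin{rmk}
Our results concern birational sections only. For sections of $\pi_1(X)\to G_K$ they say that a section comes from a point or a cusp over $K^\perf$ if it lifts to $G_{K(X)}$. We prove nothing about the existence of such lifts.
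\end{rmk}

The main case is that of the function field $K$ of a curve $C$ over $\bF_q$. Let $L$ be the fixed field of $s(G_K)$. A theorem of Efrat and Fesenko lets us evaluate any $t\in L$ at any point of $C(\overline\bF_q)$, but the value may be transcendental over $\bF_q$. In \S\ref{sec:values} we show that many values are algebraic. We also show, using the theorem of Drinfeld and Kedlaya on slopes, that after a change of coordinate each algebraic value is taken only finitely often. In \S\ref{sec:elliptic} we use Drinfeld's construction of elliptic curves to prove that all values are then algebraic. At that point $t$ has become a map of sets, and the following statement shows that this map is given by an element of $K^\perf$.

\begin{propABC}[see \S\ref{subsec:count}]\label{prop:count}
Let $U$ be a smooth affine geometrically connected curve over $\bF_q$, let $a\in\cO(U)^\times$ be non-constant, and let $y\colon U(\overline\bF_q)\to\overline\bF_q$ be a map of sets with finite fibres. Suppose that for every power $Q$ of $q$, each of the maps $y$, $y-1$, $y-a$ agrees on $U(\bF_Q)$ with some element of $\cO(U)^\times$.

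Then there are $i\geq0$ and $r\in\cO(U)^\times$ such that $y(x)^{q^i}=r(x)$ for almost all $x\in U(\overline\bF_q)$.
\end{propABC}

This is a local-global principle of the kind conjectured by Skolem; compare \cite{HaV}. Its proof uses a technique of Achinger and Stix \cite[\S3.4]{AS}, whose result extends one of \cite{Sti02}: one twists a pointwise relation by Frobenius until its degree is smaller than the number of $\bF_Q$-points at which it holds. The idea of pulling back a family of elliptic curves along a section and applying a modularity theorem comes from work over number fields, see \cite{HeV,Hos,Sti15,Ste}. In \S\ref{sec:higher} we pass to higher transcendence degree by specialization and Kummer theory, in the spirit of \cite{SaT}.

\medskip

Two examples show that the hypotheses on $K$ are needed.

\begin{example}
If $K$ is finite, then $G_K$ is free, so $G_{K(X)}\to G_K$ has a section for every geometrically integral $X$, whether or not $X$ has a point.
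\end{example}

\begin{example}\label{ex:local}
Theorem~\ref{thm:main} fails for $K=\bF_q(\!(z)\!)$ and $F=K(t)$. Extend the $z$-adic valuation to $F$ by $w(t)=\sqrt2$. Adjoin a compatible system of roots $t^{1/n}$ for $p\nmid n$, and let $M$ be the henselization of the resulting field. It has residue field $\bF_q$ and value group $\bZ\oplus\bZ_{(p)}\sqrt2$. Hence $G_M\to G_K$ is surjective with pro-$p$ kernel, and it has a section $s$ because $\mathrm{cd}_p\,G_K\leq1$. The fixed field of $s(G_K)$ is henselian for the rank one valuation $w$. A place $\xi$ as in the theorem would give a second, independent henselian valuation on this field. By the theorem of F.~K.~Schmidt \cite[Theorem 4.4.1]{EP} the field would be separably closed, which it is not.

So there is no analogue of Koenigsmann's theorem to supply an adelic point, which is where the arguments over number fields begin.
\end{example}

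\section{Preliminaries on Galois groups}
\label{sec:prelim}

\subsection{Galois equivalences}

Let $K$ be an infinite finitely generated field of characteristic $p$.

\begin{defi}
An extension $L/K$ is a \textbf{Galois equivalence} if $L$ is perfect and $G_L\to G_K$ is an isomorphism. We then write $G$ for both groups. An \textbf{evaluation} of $L/K$ is a $G$-equivariant place $\Lb\to\Kb\cup\{\infty\}$ which is the identity on $\Kb$.
\end{defi}

The fixed field in $\overline F$ of a section is a Galois equivalence. Thus Theorem~\ref{thm:main} asserts that \emph{every Galois equivalence has a unique evaluation}.

If $K'/K$ is finite, then $LK'/K'$ is again a Galois equivalence, and $\Lb=L\Kb$. By \emph{enlarging $K$} we mean this replacement. For $M/K$ algebraic and $p\nmid n$, Kummer theory gives
\begin{equation}\label{eq:kummer}
 M^\times/n\xrightarrow{\ \sim\ }(LM)^\times/n .
\end{equation}

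\begin{lemma}\label{lem:split}
Let $x$ be a closed point of a normal curve over a field $k$ of characteristic $p$, with purely inseparable residue field over $k$. If $D$ is a decomposition group at $x$, then $D\to G_k$ has a section.
\end{lemma}

\begin{proof}
The stabilizer in $D$ of a compatible system of prime-to-$p$ roots of a uniformizer surjects onto $G_k$ with pro-$p$ kernel. This surjection splits because $\mathrm{cd}_p\,G_k\leq1$, see \cite[I.3.4 and II.2.2]{Ser}.
\end{proof}

\subsection{Uniqueness}\label{subsec:unique}

Fix an elliptic curve $A/\bF_p$ whose Frobenius has trace $0$, and hence square $-p$. Then $A(K^\perf)=A(K)\otimes\bZ[1/p]$, and this is a finitely generated $\bZ[1/p]$-module by the Mordell--Weil--N\'eron theorem. Let
\[
 \kappa_\ell\colon A(L)\to\rH^1(G,T_\ell A)
\]
be the Kummer map. It induces an injection on $A(K^\perf)\otimes\bZ_\ell$. In particular, a point of $A(K^\perf)$ is determined by its Kummer classes for all $\ell\neq p$.

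\begin{lemma}\label{lem:unique}
An evaluation $\xi$ satisfies $\kappa_\ell(\xi(P))=\kappa_\ell(P)$ for all $P\in A(L)$. A Galois equivalence has at most one evaluation.
\end{lemma}

\begin{proof}
The place $\xi$ induces an equivariant homomorphism $A(\Lb)\to A(\Kb)$ which is the identity on torsion points. This gives the formula, which determines $\xi(P)\in A(K^\perf)$. Enlarging $K$, we see that $\xi$ is determined on all of $A(\Lb)$. Since $A(\Lb)$ surjects onto $\bP^1(\Lb)$, the place $\xi$ is unique.
\end{proof}

\subsection{Reminder on $\ell$-adic representations}\label{subsec:langlands}

Let $K$ be a global function field with constant field $k$. A \emph{representation} is a continuous finite-dimensional representation of $G_K$ over $\Qb_\ell$ which is unramified at almost all places. We write $\bF_v$ for the residue field at a place $v$, and $q_v$ for its order. Frobenius elements are arithmetic. We use the following four theorems.

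\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Every one-dimensional representation has a power which is trivial on $G_{K\kb}$ \cite[1.3.4]{Del80}.

\item\label{R2} Let $\rho$ be irreducible of dimension $2$ with cyclotomic determinant. At every unramified place $v$, the Frobenius eigenvalues are algebraic of complex absolute value $q_v^{1/2}$. For every $\sigma\in\Aut(\Qb_\ell)$ there is a representation $\rho^\sigma$, unramified wherever $\rho$ is, whose Frobenius polynomials at these places are the $\sigma$-conjugates of those of $\rho$ \cite[Th\'eor\`eme VII.6]{Laf}. If an inertia group acts unipotently in $\rho$, then it does so in $\rho^\sigma$ \cite[Th\'eor\`eme 9.8]{Del73}.

\item\label{R3} Suppose that the Frobenius eigenvalues of $\rho$ are algebraic at all unramified places, and fix a $p$-adic valuation of $\Qb$. Then the valuations of the eigenvalues at $v$, divided by $\log_pq_v$, form the same multiset for almost all $v$ \cite[Theorem 1.3.3(i)]{DK}.

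\item\label{R4} Let $\rho$ be irreducible of dimension $2$ with cyclotomic determinant. Suppose that its Frobenius traces are rational and that some inertia group has infinite image. Then $\rho\simeq V_\ell E\otimes\Qb_\ell$ for an elliptic curve $E/K$. This is due to Drinfeld; see \cite[Proposition 19]{SnT}.
\end{enumerate}

It is enough to check the hypothesis of \ref{R3} at a single unramified place. Indeed, each irreducible constituent has algebraic eigenvalues after a twist by a character of $G_k$ \cite[Corollaire VII.8]{Laf}, and one place shows that this character is algebraic.

\section{Values at the points of a curve}
\label{sec:values}

In \S\S\ref{sec:values}--\ref{sec:counting}, the field $K$ is the function field of a smooth projective geometrically connected curve $C$ over $k=\bF_q$, and $L/K$ is a Galois equivalence.

\subsection{Local theory}

For a place $\tv$ of $\Kb$ above a place $v$ of $K$, let $I_v\subseteq D_v\subseteq G$ be the inertia and decomposition groups of $\tv$. Let $K_v$ be the corresponding henselization, and put $L_v=LK_v$.

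\begin{lemma}\label{lem:local}
One can attach to each $\tv$ a valuation $w_{\tv}$ of $\Lb$, equivariantly for $G$, with the following properties.
\begin{enumerate}
\item\label{loc1} The valuation $w_{\tv}$ extends $\tv$, and its restriction to $L_v$ is henselian.
\item\label{loc2} If $\Gamma$ is the value group of $L_v$ and $p\nmid n$, then $\Gamma/n$ is cyclic of order $n$, generated by the value of a uniformizer of $v$.
\item\label{loc3} The inertia group of $w_{\tv}$ is a normal subgroup of $I_v$ with pro-$p$ quotient.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_{L_v}=D_v$ is the absolute Galois group of a local field of characteristic $p$. By \cite[Theorem 4.1]{EF} (see also \cite[Proposition 3.2]{Dit}), any field with such a Galois group has a henselian valuation whose value group $\Gamma$ satisfies $(\Gamma:\ell\Gamma)=\ell$ for all $\ell\neq p$. Let $w_{\tv}$ be the extension to $\Lb$ of such a valuation of $L_v$.

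By \eqref{eq:kummer}, the group $K_v^\times$ surjects onto $\Gamma/n$. So $w_{\tv}$ restricts to a non-trivial place of $\Kb$ fixed by $D_v$, and by F.~K.~Schmidt's theorem this place is $\tv$. This proves \eqref{loc1} and \eqref{loc2}. We make this choice for one $\tv$ above each $v$ and transport it by $G$.

Let $M/K_v$ be finite Galois with ramification index $e$, and let $\Gamma_M$ be the value group of $LM$. It contains $\Gamma$ with finite index, so $\Gamma_M/n$ also has order $n$. By \eqref{eq:kummer} it is generated by the value of a uniformizer of $M$. Hence $(\Gamma_M:\Gamma)$ and $e$ have the same prime-to-$p$ part. Therefore the inertia group of $w_{\tv}$ in $\Gal(M/K_v)$ has $p$-power index in that of $\tv$. It is normal in $\Gal(M/K_v)$, and \eqref{loc3} follows.
\end{proof}

We keep these valuations when we enlarge $K$. We write $w_v$ for the restriction of $w_{\tv}$ to $L$, which depends only on $v$.

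Let $Z$ be a smooth projective curve over $k$ and let $y\in Z(L)$. For $x\in C(\kb)$, choose $\tv$ above $x$. The \textbf{value} $y(x)$ is the point of $Z_{\kb}$ to which $y$ specializes under $w_{\tv}$. It is either an element of $Z(\kb)$, in which case we call it \textbf{algebraic}, or a generic point. The value does not depend on $\tv$, and $x\mapsto y(x)$ commutes with $G_k$. In particular, an algebraic value at a point of $C(\bF_Q)$ lies in $Z(\bF_Q)$. For $y\in Z(K^\perf)$ we recover the usual value.

For $t\in L\subseteq\bP^1(L)$, let $\Sigma(t)$ be the set of places of $K$ above which $t$ has algebraic values.

\begin{lemma}\label{lem:reduction}
Let $\mathcal A$ be an abelian scheme over an open subset $Z^\circ\subseteq Z$, and let $y\in Z^\circ(L)$. Let $\rho$ be the action of $G$ on $T_\ell\mathcal A_y$, and let $x\in C(\kb)$ lie above $v$.
\begin{enumerate}
\item If $y(x)\in Z^\circ(\kb)$, then $\rho$ is unramified at $v$, with the Frobenius polynomial of the abelian variety $\mathcal A_{y(x)}$ over $\bF_v$.
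\item If $y(x)$ is a generic point, then $\rho(I_v)$ is a finite $p$-group. It is trivial for almost all such $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $y$ extends to a map from the spectrum of the henselian valuation ring of $L_v$ to $Z^\circ$. So the inertia group of $w_{\tv}$ acts trivially, and the action of $D_v$ can be read off from the special fibre. In case (1) the special fibre is defined over $\bF_v$, which gives the claim. In case (2) the group $\rho(I_v)$ is pro-$p$ by Lemma~\ref{lem:local}\eqref{loc3}. It therefore injects into the image of $\rho$ modulo $\ell$, and this finite representation is unramified at almost all places.
\end{proof}

\subsection{Many values are algebraic}

The next argument is modelled on the algebraic proofs that inert primes exist, see \cite{LS}.

\begin{prop}\label{prop:inert}
Let $t\in L$, and let $K'/K$ be cyclic of prime degree $\ell\neq p$. Then infinitely many places in $\Sigma(t)$ are inert in $K'$. In particular, $\Sigma(t)$ is infinite.
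\end{prop}

\begin{proof}
Suppose not. Let $S$ be the finite set of places which ramify in $K'$, or which are inert and lie in $\Sigma(t)$.

For each $v$ there is at most one $b\in K$ with $w_v(t-b)>v(c)$ for all $c\in K^\times$. Choose $b\in K$ which does not have this property for any $v\in S$. Choose an inert place $v_1\notin S$ with $v_1(b)\geq0$, and a split place $v_\infty$. By strong approximation there is $c\in K$ with
\[
 v(c)>w_v(t-b)\ \text{ for } v\in S,\qquad v_1(c)=-1,\qquad v(c)\geq0\ \text{ for } v\notin S\cup\{v_1,v_\infty\}.
\]
Put $f=(t-b-c)/(t-b)$. For $v\in S$ we have $w_v(f-1)>0$, so $f$ is an $\ell$-th power in $L_v$. At an inert place $v\notin S$ the residue of $t$ is transcendental, so $w_v(t-a)=\min\{0,v(a)\}$ for all $a\in K$. Hence $w_{v_1}(f)=-1$, and $w_v(f)=0$ at all other inert places outside $S$.

By \eqref{eq:kummer} there is $f_0\in K^\times$ with $f/f_0\in L^{\times\ell}$, and $f_0$ is an $\ell$-th power in $K_v$ for $v\in S$. By Lemma~\ref{lem:local}\eqref{loc2} we have $v_1(f_0)\equiv-1\pmod\ell$, and $v(f_0)\equiv0\pmod\ell$ at the other inert places outside $S$. So $f_0$ is a local norm from $K'$ at every place except $v_1$, where it is not. This contradicts Artin reciprocity.
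\end{proof}

\begin{cor}\label{cor:dense}
Let $t\in L$, and let $\rho_1,\rho_2$ be two-dimensional $\ell$-adic representations with the same determinant and the same Frobenius polynomials at almost all places in $\Sigma(t)$. Suppose that $\rho_1$ is irreducible on every open subgroup of $G$. Then $\rho_2\simeq\rho_1\otimes\ep$ for a character $\ep$ with $\ep^2=1$.
\end{cor}

\begin{proof}
Let $\mathcal G$ be the image of $\rho_1\oplus\rho_2$, and let $\mathcal G_0$ be an open normal pro-$\ell$ subgroup. The set $\mathcal Z\subseteq\mathcal G$ on which the two characteristic polynomials agree is closed, and it is stable under conjugation and under taking powers. We claim that $\mathcal G_0\subseteq\mathcal Z$.

Let $1\neq g\in\mathcal G_0$. Let $\mathcal N\subseteq\mathcal G_0$ be an open normal subgroup of $\mathcal G$ with $g\notin\mathcal N$, and put $\mathcal H=\langle g\rangle\mathcal N$. Then $\mathcal H/\mathcal N$ is a non-trivial cyclic $\ell$-group. Apply Proposition~\ref{prop:inert} over the fixed field of $\mathcal H$, to the extension cut out by the quotient of $\mathcal H/\mathcal N$ of order $\ell$. We obtain infinitely many places above $\Sigma(t)$ whose Frobenius element $h\in\mathcal H$ generates $\mathcal H/\mathcal N$. Such an $h$ is a power of a Frobenius element at a place in $\Sigma(t)$, so we may assume $h\in\mathcal Z$. Then $g\in\mathcal Z\mathcal N$. As $\mathcal N$ is arbitrarily small, the claim follows.

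So $\rho_1$ and $\rho_2$ are irreducible and isomorphic on $\mathcal G_0$. The group $G$ acts on the line $\Hom_{\mathcal G_0}(\rho_1,\rho_2)$ by a character $\ep$, and $\rho_2\simeq\rho_1\otimes\ep$. Comparing determinants gives $\ep^2=1$.
\end{proof}

\subsection{Few values are repeated}

\begin{prop}\label{prop:exceptional}
Let $t\in L$. There is at most one $a\in\bP^1(K\kb)$ such that $t(x)=a(x)$ for infinitely many $x\in C(\kb)$.
\end{prop}

If such an $a$ exists, we call it the \textbf{exceptional value} of $t$.

\begin{proof}
There is a smooth projective connected curve $Z/\kb$ carrying an abelian scheme $\mathcal A$ with both ordinary and non-ordinary fibres. To see this, take a component of the moduli space of principally polarized abelian surfaces with level $n\geq3$, $p\nmid n$. Its minimal compactification has dimension $3$, and the boundary has dimension $1$ \cite[Chapter V]{FC}. A general complete intersection curve avoids the boundary and meets the dense ordinary locus. It also meets the non-ordinary locus, because the Hasse invariant is a section of an ample line bundle. We let $Z$ be its normalization.

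Choose a non-constant function $\beta\colon Z\to\bP^1$ whose only pole is a non-ordinary point. After adding a constant, all zeros of $\beta$ are ordinary. Enlarging $K$, we may assume that these objects are defined over $k$.

Suppose that two distinct elements $a,a'$ have the stated property. Enlarge $K$ so that they lie in $\bP^1(K)$. An element of $\mathrm{PGL}_2(K)$ commutes with taking values at almost all points, so we may assume that $a=0$ and $a'=\infty$. Enlarging $K$ again, we have $t=\beta(y)$ with $y\in Z(L)$.

By Lemma~\ref{lem:reduction}, the representation $V_\ell\mathcal A_y$ is unramified at almost all places. At infinitely many places it has the Frobenius polynomial of an ordinary abelian surface, and at infinitely many others that of a non-ordinary one. This contradicts \ref{R3}.
\end{proof}

We say that $y\in L$ has \textbf{finite fibres} if each element of $\bP^1(\kb)$ is the value of $y$ at only finitely many points of $C(\kb)$. Equivalently, $y$ has no exceptional value in $\bP^1(\kb)$.

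\section{Elliptic curves}
\label{sec:elliptic}

This section proves the following.

\begin{prop}\label{prop:algebraic}
If $y\in L$ has finite fibres, then all values of $y$ are algebraic.
\end{prop}

We will compare the powers $y^N$ with honest functions on one fixed cover of $C$.

\subsection{Reminder on modular curves}

Put $(m,\ell_0)=(3,3)$ if $p\neq3$, and $(m,\ell_0)=(4,2)$ if $p=3$. Enlarging $K$, we assume that $k$ contains the $m$-th roots of unity. Let $Y/k$ be the moduli scheme of elliptic curves with a basis of the $m$-torsion, let $\cE\to Y$ be the universal curve, and let $\overline Y$ be the smooth compactification of $Y$. We refer to \cite[Chapters 8--10]{KM} for the following facts.

The curve $\overline Y$ is a disjoint union of two projective lines, and all cusps are $k$-rational. At a cusp, $\cE$ is a Tate curve whose parameter has valuation $m$. The subgroup $\mu_m$ of the Tate curve corresponds to a cyclic subgroup of order $m$ of $(\bZ/m)^2$, which we call the \emph{type} of the cusp. Since $(\bZ/m)^\times=\{\pm1\}$, each component has exactly one cusp of each type.

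Let $z$ be a local parameter at a cusp, and let $\Omega$ be the fraction field of the henselian local ring there. The Tate uniformization gives:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} As a $G_\Omega$-module, $T_\ell\cE$ is an extension of $\bZ_\ell$ by $\bZ_\ell(1)$. For $\ell=\ell_0$, the submodule $\bZ_\ell(1)$ reduces modulo $m$ to the type of the cusp.
\item\label{T2} For $p\nmid N$, the field generated over $\Omega\kb$ by $\cE[mN]$ is $\Omega\kb(z^{1/N})$.
\end{enumerate}

Fix three distinct types $H_0,H_1,H_\infty$. Let $\lambda\colon\overline Y\to\bP^1$ be the map which is an isomorphism on each component and sends the cusps of type $H_c$ to $c$. We use $\lambda$ to identify one of the components with $\bP^1$. Every $t\in L\setminus k$ then defines an elliptic curve $\cE_t$ over $L$ with a basis of its $m$-torsion.

\subsection{Sharing three values}

Let $K_2$ be the maximal everywhere unramified abelian extension of $K$ of exponent $2$. It is finite over $K$ by class field theory. Let $C_2$ be its curve.

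\begin{prop}\label{prop:share}
Let $t\in L\setminus k$ be an $N$-th power in $L$, where $p\nmid N$. Suppose that the set of points $x$ for which $t(x)$ is a cusp is finite and non-empty. Then there is $u\in K_2^\times$ whose divisor is divisible by $N$, and such that for all $x\in C_2(\kb)$ and $c\in\{0,1,\infty\}$,
\[
 u(x)=c\iff t(x)=c.
\]
\end{prop}

\begin{proof}
Call a place \emph{cuspidal} if the value of $t$ above it is a cusp. Let $\rho_\ell$ be the action of $G$ on $V_\ell\cE_t\otimes\Qb_\ell$, and put $\rho=\rho_{\ell_0}$. Each $\rho_\ell$ has cyclotomic determinant, and it is unramified at almost all places by Lemma~\ref{lem:reduction}.

At a cuspidal place $v$, the field $\Omega$ of the relevant cusp embeds into the henselian field $L_v$. So \ref{T1} and \ref{T2} apply to the action of $D_v$. In particular, $I_v$ acts unipotently in each $\rho_\ell$.

\medskip\noindent\emph{Step 1. Each $\rho_\ell$ is irreducible on every open subgroup.}
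The hypotheses persist when we enlarge $K$, so it suffices to show irreducibility on $G$. Otherwise, by \ref{T1}, some one-dimensional constituent $\chi$ is trivial on $D_v$ for a cuspidal place $v$. Since $D_v$ has open image in $G_k$, it follows from \ref{R1} that $\chi$ has finite order. But $\Sigma(t)$ is infinite, so it contains a non-cuspidal place. There the Frobenius eigenvalues are those of an elliptic curve over a finite field, and these are not roots of unity.

\medskip\noindent\emph{Step 2. The representation $\rho$ is ramified exactly at the cuspidal places.}
Its image is a pro-$\ell_0$ group, because $G$ acts trivially on $\cE_t[m]$. So Lemma~\ref{lem:reduction} shows that $\rho$ is unramified at the non-cuspidal places. If it were unramified at a cuspidal place $v$, its Frobenius eigenvalues there would be $1$ and $q_v$, contradicting \ref{R2}.

\medskip\noindent\emph{Step 3. Over $K_2$, the representation $\rho$ comes from an elliptic curve.}
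Let $\sigma\in\Aut(\Qb_{\ell_0})$. The representations $\rho$ and $\rho^\sigma$ have the same determinant. Their Frobenius polynomials agree at the non-cuspidal places in $\Sigma(t)$, where they have rational coefficients. By Corollary~\ref{cor:dense} we have $\rho^\sigma\simeq\rho\otimes\ep$ with $\ep^2=1$. All inertia groups act unipotently in both $\rho$ and $\rho^\sigma$, so $\ep$ is everywhere unramified. Hence $\ep$ is trivial on $G_{K_2}$.

The Frobenius traces of $\rho|_{G_{K_2}}$ are therefore fixed by every $\sigma$, and so they are rational. By Steps 1 and 2 and \ref{R4}, there is an elliptic curve $E/K_2$ with
\[
 V_{\ell_0}E\simeq V_{\ell_0}\cE_t
\]
as $G_{K_2}$-modules. (An isomorphism over $\Qb_{\ell_0}$ gives one over $\bQ_{\ell_0}$.) By Step 2, the curve $E$ has multiplicative reduction at the cuspidal places and good reduction elsewhere.

\medskip\noindent\emph{Step 4. Matching the torsion.}
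For any $\ell\neq p$, the representations $V_\ell E$ and $V_\ell\cE_t$ of $G_{K_2}$ have the same Frobenius polynomials at the non-cuspidal places in $\Sigma(t)$. Indeed, this holds for $\ell_0$, and these polynomials do not depend on $\ell$. By Corollary~\ref{cor:dense} we get $V_\ell E\simeq V_\ell\cE_t\otimes\ep_\ell$ with $\ep_\ell^2=1$, and we take $\ep_{\ell_0}=1$. At the cuspidal places inertia acts unipotently on both Tate modules, so $\ep_\ell$ is unramified there. Replacing $E$ by an isogenous curve, we may assume that
\begin{equation}\label{eq:lattices}
 T_\ell E\simeq T_\ell\cE_t\otimes\ep_\ell\qquad\text{for all }\ell\mid mN .
\end{equation}

\medskip\noindent\emph{Step 5. The function $u$.}
By \eqref{eq:lattices} for $\ell=\ell_0$, the basis of $\cE_t[m]$ gives a rational basis of $E[m]$. This defines a point $P\in Y(K_2)$, and we put $u=\lambda(P)$.

The point $P$ specializes to a cusp exactly at the places of bad reduction of $E$, that is, at the cuspidal places. At such a place $v$, inertia acts non-trivially on $T_{\ell_0}E\simeq T_{\ell_0}\cE_t$, so its invariants form the line $\bZ_{\ell_0}(1)$ of \ref{T1}. Thus $P$ and $t$ specialize to cusps of the same type. This proves that $u(x)=c$ if and only if $t(x)=c$.

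Finally, let $v$ be a zero or a pole of $u$. We apply \ref{T2} with $z=\lambda^{\pm1}$. Since $t$ is an $N$-th power in $L$, the group $I_v$ acts trivially on $\cE_t[mN]$. By \eqref{eq:lattices} it acts trivially on $E[mN]$. So $K_2(u^{1/N})$ is unramified above $v$, which means that $N\mid v(u)$.
\end{proof}

\subsection{All values are algebraic}

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Since $\Sigma(y)$ is infinite and $y$ has finite fibres, there is $x_0\in C_2(\kb)$ with $y(x_0)\in\kb^\times$. Let $x\in C_2(\kb)$ be any point with $y(x)\neq0,\infty$. Choose a finite field $\bF_Q$ which contains the constant field of $K_2$ and over which $x$ and $x_0$ are rational. Let $h$ be the prime-to-$p$ part of the order of $\Pic^0(C_2)$, and put
\[
 N=h(Q-1),\qquad t=y^N.
\]
Then $t$ has finite fibres, and $t(x_0)=1$ is a cusp. Let $u$ be as in Proposition~\ref{prop:share}, and write $\dv(u)=ND$. The class of $D$ has order prime to $p$, so $hD=\dv(g)$ for some $g\in K_2^\times$. Hence $u=cg^{Q-1}$ for a constant $c$.

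The function $u$ has no zero or pole at $x$ or $x_0$, because $t$ has none. So $g(x)$ and $g(x_0)$ lie in $\bF_Q^\times$, and therefore
\[
 u(x)=c=u(x_0)=1 .
\]
It follows that $t(x)=1$. Thus $y(x)$ is a root of unity.
\end{proof}

\section{Counting points}
\label{sec:counting}

For $f\in K$ we write $\deg f$ for the degree of its divisor of poles. Recall that $\deg(f\pm g)$ and $\deg(fg^{\pm1})$ are at most $\deg f+\deg g$. A function which vanishes at more than $\deg f$ points of $C(\kb)$ is zero, and only finitely many functions have bounded degree.

\subsection{Reduction to units}

Let $U\subseteq C$ be a non-empty affine open subset.

\begin{lemma}\label{lem:units}
Let $y\in L$ satisfy $y(x)\in\kb^\times$ for all $x\in U(\kb)$. Then for every power $Q$ of $q$ there is $g\in\cO(U)^\times$ which agrees with $y$ on $U(\bF_Q)$.
\end{lemma}

\begin{proof}
Let $h$ be the prime-to-$p$ part of the order of the finite group $\Pic(U)$, and put $N=h(Q-1)$. By \eqref{eq:kummer} we can write $y=fz^N$ with $f\in K^\times$ and $z\in L^\times$. By Lemma~\ref{lem:local}\eqref{loc2}, the divisor of $f$ on $U$ is $ND$ for some $D$, and $hD$ is the divisor on $U$ of some $b\in K^\times$. So $g=fb^{1-Q}$ is a unit on $U$, and
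\[
 y=g\cdot(bz^h)^{Q-1}.
\]
This equation shows that the value of $bz^h$ at any $x\in U(\bF_Q)$ lies in $\kb^\times$. It therefore lies in $\bF_Q^\times$, and $y(x)=g(x)$.
\end{proof}

The next lemma is a well-known consequence of Mason's bound for the unit equation \cite{Mas}.

\begin{lemma}\label{lem:siegel}
Let $b\in\cO(U)^\times$ be non-constant. There are only finitely many $r\in K$ such that $r$, $r-1$ and $r-b$ all lie in $\cO(U)^\times$.
\end{lemma}

\begin{proof}
Suppose that $f$ and $f-1$ are units on $U$, and that $f=f_0^{p^e}$ with $f_0\in K\setminus K^p$. The map $f_0\colon C\to\bP^1$ is separable, and its fibres over $0,1,\infty$ lie outside $U$. The Riemann--Hurwitz formula bounds $\deg f_0$ in terms of $U$ alone. So $\deg f$ is bounded in terms of $U$ and $e$.

This applies to both $f=r$ and $f=r/b$. Choose $n$ with $b\notin K^{p^n}$. Then $r$ and $r/b$ are not both $p^n$-th powers. So one of them has bounded degree, and hence $\deg r$ is bounded.
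\end{proof}

\subsection{Frobenius twists}\label{subsec:count}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
We first fix some constants. The group $\Lambda=\cO(U)^\times/k^\times$ is a lattice, and $\deg$ extends to a norm on $\Lambda_\bR=\Lambda\otimes\bR$. Put $\delta=1/(8q+8)$. Partition the compact torus $(\Lambda_\bR/\Lambda)^3$ into finitely many \emph{cells}, so that the difference of any two points in one cell has a representative whose three components have norm at most $\delta$. Let $R$ be the number of cells, and put $W=(R+1)^2$. Let $S$ be the finite set of $x\in U(\kb)$ such that $y(x)$ has degree at most $W$ over $k$. None of this depends on $Q$.

Let $Q$ be a large power of $q$, and put $X=U(\bF_Q)\setminus S$. By the Weil bound we have $\#X>Q/2$. Therefore:
\begin{equation}\label{eq:principle}
 \text{a function of degree at most $Q/2$ which vanishes on $X$ is zero.}
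\end{equation}
Put $(b_0,b_1,b_2)=(0,1,a)$, and let $g_\nu$ be a unit that agrees with $y-b_\nu$ on $U(\bF_Q)$. Consider the points
\[
 \theta_i=\frac{q^i}{Q-1}\,(g_0,g_1,g_2)\in(\Lambda_\bR/\Lambda)^3,\qquad 0\leq i<W .
\]

Suppose that $i\neq j$ and that $\theta_i,\theta_j$ lie in the same cell. Then $g_\nu^{q^j-q^i}$ is the product of a $(Q-1)$-th power of a unit and a unit $\alpha_\nu$ with $\deg\alpha_\nu\leq\delta Q$. On $X$ we obtain
\begin{equation}\label{eq:twist}
 y^{q^j}-b_\nu^{q^j}=\alpha_\nu\cdot\big(y^{q^i}-b_\nu^{q^i}\big),\qquad\nu=0,1,2 .
\end{equation}
The equations for $\nu=0$ and $\nu=1$ give $(\alpha_0-\alpha_1)\,y^{q^i}=1-\alpha_1$ on $X$. If $\alpha_0(x)=\alpha_1(x)$ for some $x\in X$, then both are equal to $1$. In that case $y(x)^{q^j}=y(x)^{q^i}$, which contradicts $x\notin S$. So the function
\[
 r_i=\frac{1-\alpha_1}{\alpha_0-\alpha_1}
\]
has degree at most $3\delta Q$ and agrees with $y^{q^i}$ on $X$.

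Such a function $r_i$ thus exists for every index $i$ that shares its cell with another index. At most $R$ indices do not. Since $W=(R+1)^2$, we can find $R+1$ consecutive indices for which $r_i$ exists. For neighbouring indices in this block, $r_{i+1}-r_i^q$ vanishes on $X$ and has degree at most $3(q+1)\delta Q=3Q/8$. By \eqref{eq:principle} we get $r_{i+1}=r_i^q$.

Two indices $i<j$ in the block lie in the same cell. For this pair, \eqref{eq:twist} says that
\[
 r_j-b_\nu^{q^j}-\alpha_\nu\cdot\big(r_i-b_\nu^{q^i}\big)
\]
vanishes on $X$. Its degree is at most $7\delta Q+2q^W\deg a$, which is less than $Q/2$ for large $Q$. So it is zero. Now $r_j=r_i^{q^{j-i}}$, and $r_i-b_\nu^{q^i}$ is non-zero because it does not vanish on $X$. We conclude that
\[
 \big(r_i-b_\nu^{q^i}\big)^{q^{j-i}-1}=\alpha_\nu .
\]
Hence $r_i$, $r_i-1$ and $r_i-a^{q^i}$ are units on $U$.

Since $i<W$, Lemma~\ref{lem:siegel} confines the pair $(i,r_i)$ to a finite set that is independent of $Q$. One pair $(i,r)$ therefore occurs for infinitely many $Q$ of the form $q^{n!}$. For this pair we have $y^{q^i}=r$ on all of $U(\kb)\setminus S$.
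\end{proof}

\subsection{The case of global fields}

\begin{proof}[Proof of Theorem~\ref{thm:main} when $K$ has transcendence degree $1$]
Let $t\in\Lb$. We claim that there is $\xi(t)\in\bP^1(\Kb)$ which has the same reduction as $t$ at $w_{\tv}$ for all $\tv$ above almost all places of $K$. Such an element is clearly unique.

To prove the claim we may enlarge $K$, and we may replace $t$ by $\gamma(t)$ for $\gamma\in\mathrm{PGL}_2(K)$. By Proposition~\ref{prop:exceptional} we may thus assume that $t\in L$, and that the exceptional value of $t$, if there is one, lies in $K\setminus k$. Then $t$ has finite fibres, so all its values are algebraic by Proposition~\ref{prop:algebraic}.

Choose $a\in K\setminus k$ different from the exceptional value. There is an affine open $U\subseteq C$ on which $a$ is a unit and on which $t$, $t-1$ and $t-a$ take values in $\kb^\times$. By Lemma~\ref{lem:units}, the map $x\mapsto t(x)$ satisfies the hypotheses of Proposition~\ref{prop:count}. So the claim holds with $\xi(t)=r^{1/q^i}$.

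The elements $t$ with $\xi(t)\neq\infty$ are those that are integral above almost all places. They form a subring of $\Lb$. By uniqueness, $\xi$ is a homomorphism on this subring and the identity on $\Kb$, and $\xi(1/t)=0$ whenever $\xi(t)=\infty$. Thus $\xi$ is a place. It is equivariant because the family $(w_{\tv})$ is. It is the only evaluation by Lemma~\ref{lem:unique}.
\end{proof}

\section{Higher transcendence degree}
\label{sec:higher}

We finish the proof of Theorem~\ref{thm:main} by induction. Let $L/K$ be a Galois equivalence, where $K$ has transcendence degree $d\geq2$. We change notation and let $k\subseteq K$ be a finitely generated subfield of transcendence degree $d-1$. By induction the theorem holds over $k$ and its finite extensions. After enlarging $K$ and $k$, we can always assume that $K=k(C)$ for a smooth projective geometrically connected curve $C/k$, and that any given point of $C(\kb)$ is rational.

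\subsection{Specialization}

Call a place $\pi\colon\Lb\to\kb\cup\{\infty\}$ \textbf{special} if it is the identity on $\kb$ and is equivariant for some closed subgroup $H\subseteq G$ that maps isomorphically onto an open subgroup of $G_k$. This notion is unchanged when we enlarge $K$ and $k$. The set of special places is stable under conjugation by $G$.

\begin{lemma}\label{lem:special}
Above every $x\in C(\kb)$ there is a special place. If $x\in C(k)$, we can take $H$ to map onto $G_k$.
\end{lemma}

\begin{proof}
We may assume that $x\in C(k)$. Choose a $\kb$-place $\tilde x$ of $\Kb$ above $x$. By Lemma~\ref{lem:split}, its decomposition group contains a subgroup $H$ mapping isomorphically onto $G_k$. The extension $\Lb^H/k$ is a Galois equivalence, so by induction it has an evaluation $\pi$. Both $\pi|_{\Kb}$ and $\tilde x$ are evaluations of $\Kb^H/k$. They are equal by Lemma~\ref{lem:unique}.
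\end{proof}

Let $A$ be the elliptic curve of \S\ref{subsec:unique}. If $\pi$ is special, with group $H$, then Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:specialize}
 \kappa_\ell(P)|_H=\kappa_\ell(\pi(P))\qquad\text{for all }P\in A(L).
\end{equation}

\begin{prop}\label{prop:higher}
For every $P\in A(\Lb)$ there is $P'\in A(\Kb)$ with $\pi(P)=\pi(P')$ for all special places $\pi$.
\end{prop}

\begin{proof}
We may assume that $P\in A(L)$ and that $C$ has a rational point $x_0$. By \eqref{eq:specialize}, it suffices to find $P'\in A(K^\perf)$ with the same Kummer classes as $P$. Let $\pi_0$ be a special place above $x_0$ whose group $H_0$ maps onto $G_k$. Subtracting $\pi_0(P)\in A(k^\perf)$ from $P$, we may assume that $\pi_0(P)=0$.

Let $J$ be the Jacobian of $C$. Let $M=\Hom_k(J,A)$, which we identify with the group of points of $A(K)$ that vanish at $x_0$.

The restriction of $\kappa_\ell(P)$ to $G_{K\kb}$ is an equivariant homomorphism $G_{K\kb}\to T_\ell A$. On the inertia group at a point of $C(\kb)$ it induces a map $\bZ_\ell(1)\to T_\ell A$ which is equivariant for an open subgroup of $G_k$. This subgroup contains an element that acts on $\overline\bF_p$ as the $p^{2n}$-th power map for some $n\geq1$. That element acts by $p^{2n}$ on the source and by $(-p)^n$ on the target, so the map is zero. We thus obtain an element
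\[
 \varphi_\ell\in\Hom_{G_k}(T_\ell J,T_\ell A)=M\otimes\bZ_\ell .
\]
The equality is Tate's conjecture for homomorphisms over finitely generated fields of characteristic $p$, proved by Zarhin and Mori, see \cite{Zar}.

Extend $\kappa_\ell$ linearly to $M\otimes\bZ_\ell$. The class $\kappa_\ell(P)-\kappa_\ell(\varphi_\ell)$ vanishes on $G_{K\kb}$, so it is inflated from $G_k$. By \eqref{eq:specialize} it also vanishes on $H_0$. Hence
\begin{equation}\label{eq:phi}
 \kappa_\ell(P)=\kappa_\ell(\varphi_\ell).
\end{equation}

It remains to show that all the $\varphi_\ell$ come from one element of $M[1/p]$. A non-zero element of $M$ is a surjection $C(\kb)\to A(\kb)$, and $A(\kb)$ contains points of infinite order. As $M$ is free of finite rank, there are points $x_1,\dots,x_n\in C(\kb)$ such that evaluation at these points is injective on $M$. Choose special places $\pi_i$ above them. Choose a finite extension $k'/k$ over which the $x_i$ are rational, and such that each $\pi_i$ is equivariant for a subgroup $H_i$ mapping isomorphically onto $G_{k'}$. Evaluation at the $x_i$ is then an injection
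\[
 e\colon M[1/p]\hookrightarrow B:=A(k'^{\,\perf})^n
\]
of finitely generated $\bZ[1/p]$-modules. Put $b=(\pi_i(P))_i\in B$.

Restricting \eqref{eq:phi} to the $H_i$ and using \eqref{eq:specialize}, we find that $b=e(\varphi_\ell)$ in $B\otimes\bZ_\ell$. So the image of $b$ in the cokernel of $e$ vanishes after tensoring with $\bZ_\ell$ for every $\ell\neq p$, and hence it is zero. Write $b=e(P')$ with $P'\in M[1/p]\subseteq A(K^\perf)$. Since $e\otimes\bZ_\ell$ is injective, we have $\varphi_\ell=P'$ for every $\ell$. By \eqref{eq:phi}, the points $P$ and $P'$ have the same Kummer classes.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t\in\Lb$. Lift it along a non-constant map $A\to\bP^1$ over $\bF_p$ and apply Proposition~\ref{prop:higher}. We obtain $\xi(t)\in\bP^1(\Kb)$ with
\[
 \pi(t)=\pi(\xi(t))\qquad\text{for all special places }\pi .
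\]
By Lemma~\ref{lem:special}, two elements of $\bP^1(\Kb)$ are equal if they agree at all special places above infinitely many points of $C(\kb)$. So $\xi(t)$ is unique. It follows that $\xi$ is $G$-equivariant and is the identity on $\Kb$.

Suppose that $\xi(t_1)$ and $\xi(t_2)$ are finite. Then $\pi(t_1)$ and $\pi(t_2)$ are finite for all special places $\pi$ above almost all points. Hence $\xi(t_1+t_2)=\xi(t_1)+\xi(t_2)$ and $\xi(t_1t_2)=\xi(t_1)\xi(t_2)$. Likewise, $\xi(t)=\infty$ implies $\xi(1/t)=0$. So $\xi$ is an evaluation of $L/K$, and it is unique by Lemma~\ref{lem:unique}.
\end{proof}

\end{document}
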